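# The Mott–Berezinskiĭ exponent in continuous disordered media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the low-frequency AC conductivity of a continuous Anderson insulator has the Mott–Berezinskiĭ order $\omega^2\ln^{d+1}(1/\omega)$ in every dimension $d$, in the sense of an average over $\ln\omega$. The medium has a position-dependent mass, a bounded background potential with arbitrary correlations, and an independent alloy potential of any nonzero strength. Beyond exponential localization, nothing is assumed about the wave functions. The upper bound holds at every localized Fermi energy and follows from the curvature of the levels in a uniform electric field. The matching lower bound holds for all but a small set of Fermi energies in a range above the spectral edge, and follows from analytic continuation of the exact tunneling amplitude. In this class of media, neither the correlations of the background nor the mass profile can change the exponent.

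---

When the Fermi energy $E_F$ of a disordered solid lies among localized states, no direct current flows at zero temperature. The solid still absorbs radiation of arbitrarily low frequency. Mott attributed this absorption to pairs of distant states that hybridize [1], and Berezinskiĭ confirmed his prediction for weakly disordered wires [2]. With $\hbar=e=1$, the Mott–Berezinskiĭ (MB) law is

$$\sigma(\omega)\propto \nu^2\xi^{d+2}\,\omega^2\ln^{d+1}(1/\omega),\qquad \omega\to0, \tag{1}$$

where $\nu$ is the density of states and $\xi$ the localization length.

Hayoun, Gruzberg and Filoche [3] recently extended Mott's argument to continuous media without a uniform localization length. Using the localization landscape [4], they obtain

$$\sigma(\omega)\propto\nu^2\omega^2\,\mathbb E_\omega(X^2). \tag{2}$$

Here $\mathbb E_\omega(X^2)$ is the second moment of the Euclidean distance between basins of the effective potential at Agmon distance about $\ln(1/\omega)$. Their derivation is heuristic and leaves three points open:

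- The basins are assumed well separated, and each pair is treated as an isolated two-level system.
- The Agmon estimate, which is an upper bound, is used as the true size of the tunneling amplitude. Interference and intermediate resonances are not controlled.
- The frequency dependence of $\mathbb E_\omega(X^2)$ is found only when $\xi$ is uniform. The authors ask whether other kinds of disorder could alter it.

Equation (1) has also been obtained by a density expansion [5] and by instanton methods [6]. The closest rigorous result is that of Klein, Lenoble and Müller [7]. For the lattice Anderson model they prove an upper bound $C\omega^2\ln^{d+2}(1/\omega)$, and they question whether $d+1$ is the right exponent. Their proof uses Minami's estimate [8], whose absence they identify as the obstacle to a continuum version. The continuum level-spacing estimate of Ref. [9] decays only logarithmically in the spacing, which is too slow for this purpose. We know of no earlier bound of MB order, upper or lower, in the continuum for $d\ge2$.

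The purpose of this work is to prove both bounds, with exponent $d+1$, for the continuum Hamiltonian considered in Ref. [3]. We use neither Minami's estimate nor any hypothesis on basins or isotropy.

We consider on $L^2(\mathbb R^d)$ the operator

$$H=H_0+\sum_{j\in\mathbb Z^d}v_j\phi_j,\qquad H_0=-\nabla\!\cdot a\nabla+U,\qquad a=\frac1{2m^*}>0,$$

with $\phi_j(r)=\phi(r-j)$, under the following assumptions.

**(A1)** The pair $(a,U)$ is stationary and ergodic under lattice translations. The functions $a$, $1/a$, $\nabla a$ and $U$ are bounded by a deterministic constant. We choose the zero of energy so that $\inf\operatorname{spec}H_0=0$ almost surely.

**(A2)** The $v_j$ are independent, identically distributed, and independent of $(a,U)$. Their density $p$ has bounded variation, is supported on $[0,\bar v]$, and is bounded away from zero there.

**(A3)** The function $\phi\ge0$ has compact support, is bounded away from zero on the unit cube centered at $0$, and satisfies

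$$\sum_j\phi_j(r)=1,\qquad \sum_j j\,\phi_j(r)=r. \tag{3}$$

An example is $\phi(r)=\prod_\alpha(1-|r_\alpha|)_+$, for which the alloy potential is the multilinear interpolation of the $v_j$. The background need not be mixing, and $\bar v>0$ may be arbitrarily small.

Below, $|\cdot|$ is the maximum norm and $\chi_x$ is the indicator of the unit cube centered at $x\in\mathbb Z^d$. A box $\Lambda$ is a cube of odd side centered at the origin, and $H_\Lambda$ is the Dirichlet restriction of $H$. We express Mott's hypothesis of localization, in a bounded open energy interval $\mathcal I$, by the usual fractional-moment bound.

**(L)** There are $s\in(0,1)$ and $\xi,C<\infty$ such that

$$\mathbb E\|\chi_x(H_\Lambda-z)^{-1}\chi_y\|^s\le Ce^{-|x-y|/\xi}$$

for $\operatorname{Re}z\in\mathcal I$, $0<|\operatorname{Im}z|\le1$, and $\Lambda$ any box or $\mathbb R^d$.

This bounds an average, and individual states may have different localization lengths. For constant mass, periodic $U$ and the example above, (L) is a theorem near the bottom of the spectrum for every $\bar v>0$ [10, 11]. We use the formulation of Ref. [12].

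Let $X$ be the first position coordinate and $P_I$ the spectral projection of $H$ on an interval $I$. For disjoint intervals $I,J$ with closures in $\mathcal I$, the Kubo–Greenwood dipole strength per unit volume is

$$\Psi(I\times J)=\mathbb E\|P_JXP_I\chi_0\|_2^2,$$

where $\|\cdot\|_2$ is the Hilbert–Schmidt norm. As in Ref. [7], this defines a measure on pairs $E\le E_F<E'$. The zero-temperature conductivity averaged over $[0,\omega]$ is

$$\bar\sigma(\omega)=\frac\pi\omega\int_{E\le E_F<E'\le E+\omega}(E'-E)\,d\Psi(E,E'). \tag{4}$$

Fix a compact interval $\mathcal J\subset\mathcal I$ of Fermi energies, of positive length, and $0<\omega_0<\min\{1/2,\operatorname{dist}(\mathcal J,\partial\mathcal I)\}$. Set

$$S(\omega)=\int_\omega^{\omega_0}\frac{\bar\sigma(\omega')}{\omega'^2}\,\frac{d\omega'}{\omega'},\qquad D(\omega)=\frac{S(\omega)}{\ln(1/\omega)} .$$

Thus $D$ is the mean of $\bar\sigma/\omega^2$ on a logarithmic frequency scale. It is the exact counterpart of the mean of $\nu^2\mathbb E_\omega(X^2)$ in Eq. (2).

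**Theorem.** *Assume (A1)–(A3) and (L). There are constants $c,C>0$ with the following properties.*

*(a) For every $E_F\in\mathcal J$ and $\omega<\omega_0$,*

$$D(\omega)\le C\ln^{d+1}(1/\omega).$$

*(b) Suppose $\mathcal J\subset(0,\bar v)$. If $R\ge C$ and $\ln(1/\omega)\ge e^{CR^d}$, then*

$$D(\omega)\ge e^{-CR^d}\ln^{d+1}(1/\omega)$$

*for all $E_F\in\mathcal J$ outside a set, depending on $\omega$ and $R$, of Lebesgue measure at most $e^{-cR}$.*

When $\mathcal J\subset(0,\bar v)$, the theorem gives the MB law in two forms:

$$c\ln^{d+1}\frac1\omega\le\int_{\mathcal J}D(\omega)\,dE_F\le C\ln^{d+1}\frac1\omega\quad\text{for small }\omega, \tag{5}$$

$$\lim_{\omega\to0}\frac{\ln D(\omega)}{\ln\ln(1/\omega)}=d+1\quad\text{for almost every }E_F\in\mathcal J. \tag{6}$$

For Eq. (5), fix $R$ large. For Eq. (6), take $\ln(1/\omega_k)=2^k$ and $R_k=(2/c)\ln k$. The exceptional sets have summable measures and $e^{CR_k^d}=2^{o(k)}$. The Borel–Cantelli lemma and the monotonicity of $S$ then give the limit.

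Part (a) also controls single frequencies. Since $\omega\bar\sigma(\omega)$ increases, $S(\omega)\ge\frac7{24}\bar\sigma(\omega)/\omega^2$ for $\omega\le\omega_0/2$, so the bound of Ref. [7] holds in the continuum. By Markov's inequality, the sharper bound $\bar\sigma(\omega')\le A\omega'^2\ln^{d+1}(1/\omega')$ fails on at most a fraction $C/A$ of $[\omega,\sqrt\omega]$, measured on the logarithmic scale.

We first prove the upper bound. The idea is that each resonant pair bends the energy levels when an electric field is varied, while the slopes of the levels stay bounded. Level curvature as a probe of transport goes back to Edwards and Thouless [13], and field-driven avoided crossings of Mott pairs are discussed in Ref. [14]. We need the following deterministic inequality.

**Lemma 1.** *Let $A$ be self-adjoint and bounded below, with compact resolvent. Let $Y=Y^*$ with $\|Y\|\le1$. Denote by $E_1\le E_2\le\cdots$ the eigenvalues of $A+tY$, and by $Y_{nm}$ the matrix elements of $Y$ in its eigenbasis. If $A$ has $n_*$ eigenvalues in $[-4\eta,4\eta]$, then*

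$$\int_{-\eta}^{\eta}dt\sum_{-2\eta\le E_n<E_m\le2\eta}\frac{|Y_{nm}|^2}{E_m-E_n}\le5n_*^2 . \tag{7}$$

*Proof.* Each $E_n(t)$ is 1-Lipschitz. The lower index in Eq. (7) is therefore one of at most $n_*$ indices $N$ with $|E_N(0)|\le3\eta$. Fix such an $N$.

Choose a smooth function $g$ with $g=0$ below $-3\eta$, $g'=1$ above $-2\eta$, and $0\le g''\le2/\eta$. Put $\mathcal E(t)=\sum_{n\le N}g(E_n(t))$. At most $n_*$ indices $n\le N$ have $E_n(t)>-3\eta$, so $|\mathcal E'|\le n_*$.

By Rellich's theorem [15], the eigenvalues and eigenvectors form analytic branches. Except at finitely many crossings, second-order perturbation theory gives

$$\mathcal E''=\sum_{n,m\le N}\frac{g'(E_n)-g'(E_m)}{E_n-E_m}|Y_{nm}|^2-2\sum_{\substack{n\le N<m\\E_n<E_m}}g'(E_n)\frac{|Y_{nm}|^2}{E_m-E_n},$$

where the first quotient means $g''(E_n)$ if $E_n=E_m$. A term of the first sum vanishes unless one of its two energies exceeds $-3\eta$. Since $\sum_m|Y_{nm}|^2\le1$, that sum is at most $4n_*/\eta$.

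Because $g$ is nondecreasing, $\mathcal E$ is the minimum of $\sum g$ over all choices of $N$ branches. Hence $\mathcal E'$ can only jump downward, and the integral of $\mathcal E''$ over the smooth pieces is at least $-2n_*$. Keeping only $n=N$ in the second sum, we obtain

$$2\int_{-\eta}^{\eta}dt\;g'(E_N)\sum_{E_m>E_N}\frac{|Y_{Nm}|^2}{E_m-E_N}\le2n_*+8n_* .$$

Summing over $N$ proves Eq. (7). ∎

By Eq. (3), the disorder itself can produce a uniform field and a uniform energy shift. Let $\Lambda$ have large side $L$, put $\eta=L^{-d}$, and form from the eigenstates of $H_\Lambda$ the sum

$$\Xi(v)=\sum_{E_F-\eta<E_n\le E_F<E_m\le E_F+\eta}\frac{|X_{nm}|^2}{(E_m-E_n)^2}.$$

Only $O(L^d)$ couplings enter $H_\Lambda$. Let $L'\le CL$ be the largest value of $|j_1|$ among them, and put $Y=X/L'$, so that $\|Y\|\le1$ on $\Lambda$. For $|\mu|,|t|\le\eta$, the shift $\zeta_j=-\mu+tj_1/L'$ changes $H_\Lambda$ into $H_\Lambda-\mu+tY$. It moves each coupling by at most $2\eta$.

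Define $\tilde p(v)=\sup_{|\zeta|\le2\eta}p(v+\zeta)$. Bounded variation gives $Z=\int\tilde p\le1+C\eta$, so $Z^{CL^d}$ is bounded. Let $\mathbb E_q$ denote expectation with single-site density $q=\tilde p/Z$. Changing variables and using $p(v_j+\zeta_j)\le Zq(v_j)$ gives

$$\mathbb E\,\Xi(v)\le C\,\mathbb E_q\,\Xi(v+\zeta).$$

We average this inequality over $\mu$ and $t$. A given pair of levels straddles $E_F+\mu$ on a set of $\mu$ of length $E_m-E_n$, which cancels one power of the denominator. Lemma 1, applied to $A=H_\Lambda-E_F$, then gives

$$\mathbb E\,\Xi\le C L^2\eta^{-2}\,\mathbb E_q\,n_*^2\le CL^{2d+2}. \tag{8}$$

The last step uses $\mathbb E_q\,n_*^2\le C$, proved in Appendix A. Equation (8) takes the place of Minami's estimate. It allows any degeneracy of the levels and does not require localization.

Localization is needed only to return to infinite volume. Appendix B shows that if $x\in\Lambda$ is at distance at least $L/4$ from $\partial\Lambda$, then

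$$\Big|\Psi(I\times J)^{1/2}-\big(\mathbb E\|P^\Lambda_JXP^\Lambda_I\chi_x\|_2^2\big)^{1/2}\Big|\le Ce^{-cL}, \tag{9}$$

uniformly in $I$ and $J$. Take $I=(E_F-\omega',E_F]$ and $J=(E_F,E_F+\omega']$. Equation (4) gives $\bar\sigma(\omega')\le\pi\Psi(I\times J)$. Averaging over the admissible $x$ gives

$$\bar\sigma(\omega')\le CL^{-d}\,\mathbb E\sum_{E_n\in I,\,E_m\in J}|X_{nm}|^2+Ce^{-cL}.$$

Choose $L$ to be a large multiple of $\ln(1/\omega)$, so that $e^{-cL}\le\omega^2$. For small $\omega$ we have $\sqrt\omega\le\eta$. We integrate against $d\omega'/\omega'^3$ over $[\omega,\sqrt\omega]$. A pair contributes only when $\omega'\ge(E_m-E_n)/2$, so its weight is at most $2/(E_m-E_n)^2$. By Eq. (8),

$$S(\omega)-S(\sqrt\omega)\le CL^{-d}\,\mathbb E\,\Xi+C\le C\ln^{d+2}(1/\omega).$$

Summing over $\omega,\omega^{1/2},\omega^{1/4},\dots$ proves part (a).

We now turn to the lower bound. We must show that a positive fraction of the pairs of sites at distance of order $\ln(1/\omega)$ can be tuned into resonance with a splitting larger than $\omega$. The difficulty is to exclude destructive interference in the medium between them.

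By compactness, it suffices to fix $E_*\in\mathcal J$ and treat $E_F=E_*+z\in\mathcal J$ with $|z|\le\delta$. Here we set

$$\delta=\tfrac1{10}\min\{E_*,\bar v-E_*,1\},\qquad b=\tfrac12(E_*+\bar v).$$

From now on, put $M=e^R$ and $L=\lfloor\ln(1/\omega)/(M+1)\rfloor$. Let $\Lambda$ have side $L_1$, a large fixed multiple of $ML$, so that the error in Eq. (9) is at most $Ce^{-2ML}$.

We write $A\lesssim B$ for $A\le e^{CR^d}B$, and $o(1)$ for a quantity of size $\lesssim1/L$. The constants $c,C$ never depend on $R$ or $L$. Under the hypothesis of part (b), with its constant large enough, $o(1)$ is smaller than any prescribed factor $e^{-CR^d}$.

Since $\inf\operatorname{spec}H_0=0$, there is a length $\ell$ with the following property. With probability $p_0>0$, the Dirichlet ground-state energy of $H_0$ in the cube of side $\ell$ around a site $i$ is below $E_*-4\delta$. We then call $i$ *favorable*. Let $W_i$ be the sum of the $\phi_j$ whose supports meet this cube, and put $\Omega_i=\{W_i>0\}$. Thus $0\le W_i\le1$, and $W_i=1$ on the cube.

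The Cauchy–Schwarz inequality for the number of favorable sites in a cube of side $L$, together with stationarity, gives

$$\sum_{|y|\le L}\mathbb P(0\text{ and }y\text{ are favorable})\ge p_0^2L^d .$$

For small $c_0$, the sites with $|y_1|<c_0L$ contribute at most $p_0^2L^d/2$. We restrict all sums below to $|y|\le L$ and $|y_1|\ge c_0L$.

The sites within distance $R$ of $0$ or of $y$ form two *cells*. Let $\mathcal A_y$ be the event that $0$ and $y$ are favorable and that $|v_j-b|\le\delta$ throughout both cells. Then $\sum_y\mathbb P(\mathcal A_y)\gtrsim L^d$. On $\mathcal A_y$, define

$$\mathcal L(z)=H_\Lambda-E_*-zw,\qquad w=\sum_{j\notin\text{cells}}\phi_j,\qquad G(z)=\mathcal L(z)^{-1}.$$

For real $z$, let $v^z$ be the configuration obtained by adding $z$ to the couplings in the cells. Then $\mathcal L(z)=H_\Lambda(v^z)-E_F$. Each cell is a thick barrier, and we dig a well at its center by passing to

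$$\mathcal L(z)-\lambda_0W_0-\lambda_yW_y,\qquad \lambda\in[0,b-2\delta]^2 . \tag{10}$$

For $|z|\le\delta$, all couplings remain in $[0,\bar v]$.

Appendix C constructs the exact tunneling amplitude $\tau(z)$ between the two wells at resonance. It is analytic on an open set $\mathcal D\subset\mathbb C$. We call a real $z$ *transparent* if $z\in\mathcal D$ and $|\tau(z)|\ge e^{-ML}$. The next two lemmas are proved in Appendices C and D.

**Lemma 2.** *For every configuration in $\mathcal A_y$, the values $z\in[-\delta,\delta]$ that are not transparent have measure at most $Ce^{-cR}$.*

**Lemma 3.** *Fix $c_1>0$. Suppose that $z$ is transparent and that, for some $Q\lesssim1$,*

$$\|G(z)\|\le L^{d+1},\qquad \|e^{c_1|r-i|}G(z)W_i^{1/2}\|\le Q\quad(i=0,y). \tag{11}$$

*Then there are $t\in[e^{-(M+1)L},e^{-cL}]$ and a set of depths $\lambda\in[0,b-2\delta]^2$ of area $\gtrsim t^2$ with the following properties. The operator (10) has exactly two eigenvalues in $[-4t,4t]$, lying within $t/10$ of $\pm t$. Their normalized eigenfunctions satisfy*

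$$|\langle\psi_+,X\psi_-\rangle|\ge c_0L/4,\qquad \|1_{\Omega_i}\psi_-\|\gtrsim1\quad(i=0,y). \tag{12}$$

We can now count resonant pairs. By Lemma 2, Fubini's theorem and Markov's inequality, every $z$ outside a set of measure $Ce^{-cR}$ satisfies

$$\sum_y\mathbb P(\mathcal A_y\text{ holds and }z\text{ is transparent})\ge\tfrac12\sum_y\mathbb P(\mathcal A_y)\gtrsim L^d .$$

Fix such a $z$. The map $v\mapsto v^z$ changes the probability density by a factor at most $e^{CR^d}$. The images of these events therefore also have probabilities summing to $\gtrsim L^d$.

In terms of the new configuration, $G(z)=(H_\Lambda-E_F)^{-1}$. Bound (L) extends to this real energy by Fatou's lemma. With $c_1=1/(2\xi)$, it bounds the $s$th moment of the weighted norm in Eq. (11) by a constant. Together with the Wegner estimate of Appendix A, this shows that Eq. (11) fails with probability at most $CL_1^dL^{-d-1}+CQ^{-s}$.

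We choose $Q=e^{CR^d}$ large enough and discard these failures. This leaves events $\mathcal C_y$ on which Lemma 3 applies, with $\sum_y\mathbb P(\mathcal C_y)\gtrsim L^d$.

Put $t_k=2^{-k}$, and let $\mathcal C_{y,k}$ be the part of $\mathcal C_y$ where $t_k/2<t\le t_k$. Only scales $e^{-(M+1)L}\le t_k\le 2e^{-cL}$ occur. Set

$$I_k=(E_F-2t_k,E_F-t_k/4],\qquad J_k=(E_F+t_k/4,E_F+2t_k].$$

Let $\mathcal B_{y,k}$ be the event that $H_\Lambda$ has exactly one eigenvalue in each of $I_k$ and $J_k$, with eigenfunctions obeying Eq. (12).

Digging wells of fixed depths $\lambda$ shifts a bounded number of couplings, so it changes the density by a bounded factor. The configurations of $\mathcal C_{y,k}$ that it sends into $\mathcal B_{y,k}$ thus have probability at most $C\,\mathbb P(\mathcal B_{y,k})$. Integrating over $\lambda$ and applying Lemma 3 gives

$$\mathbb P(\mathcal B_{y,k})\gtrsim t_k^2\,\mathbb P(\mathcal C_{y,k}).$$

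For fixed $k$, a configuration belongs to $\lesssim1$ of the events $\mathcal B_{y,k}$, because $\psi_-$ is normalized and the sets $\Omega_y$ have bounded overlap. Therefore

$$\sum_kt_k^{-2}\,\mathbb E\|P^\Lambda_{J_k}XP^\Lambda_{I_k}1_{\Omega_0}\|_2^2\gtrsim L^2\sum_{y,k}t_k^{-2}\,\mathbb P(\mathcal B_{y,k})\gtrsim L^{d+2}.$$

The set $\Omega_0$ is covered by a bounded number of unit cubes. By the choice of $L_1$, Eq. (9) gives the same lower bound for $\sum_kt_k^{-2}\Psi(I_k\times J_k)$.

Finally, Eq. (4) gives $\bar\sigma(\omega')\ge\frac\pi{16}\Psi(I_k\times J_k)$ for $4t_k\le\omega'\le8t_k$. These intervals lie in $[\omega,\omega_0]$ and do not overlap. Hence $S(\omega)\gtrsim L^{d+2}\gtrsim\ln^{d+2}(1/\omega)$, which proves part (b).

Let us compare the result with the landscape formula. Integrating Eq. (2) over $\ln\omega$ expresses $S(\omega)$ as the second moment of an Agmon ball of radius $\ln(1/\omega)$. If the Agmon and Euclidean distances are comparable, this moment has order $\ln^{d+2}(1/\omega)$, in agreement with Eq. (5). The theorem establishes this order directly from the Kubo formula, whatever the geometry of the basins. It also answers the question of Ref. [3] within the present class: a medium with a different mean exponent over a range of Fermi energies must violate one of our hypotheses.

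In conclusion, the MB exponent $d+1$ holds for continuous media in every dimension, with a variable mass and an arbitrarily correlated background, provided the states are exponentially localized.

Several questions remain open. We do not determine the prefactor, so we do not test whether the landscape metric gives its correct value. The two-sided law is an average over $\ln\omega$, and the lower bound omits a small set of Fermi energies. The second identity in Eq. (3) is used only for the upper bound, and it would be useful to remove it.

## Appendix A: Counting the levels

Let the couplings have a density $q$ that is bounded above and away from zero on its support, an interval contained in $[-1,\bar v+1]$. Let $\Lambda$ have side $L$, and let $n(I)=\operatorname{Tr}P_I^\Lambda$ for an interval $I$ in a fixed bounded energy range. We show that, uniformly in the background,

$$\mathbb E_q\,n(I)\le C|I|L^d,\qquad \mathbb E_q\,n(I)^2\le C|I|L^d\big(1+|I|L^d\big). \tag{13}$$

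The first bound is Wegner's estimate. The second follows the decoupling idea of Ref. [16], but uses none of its results on Minami's estimate.

We use the spectral averaging inequality [17, Cor. 4.2]. For every fixed vector $f$,

$$\int q(v_j)\,\langle f,\phi_j^{1/2}P^\Lambda_I\phi_j^{1/2}f\rangle\,dv_j\le C\|q\|_\infty|I|\,\|f\|^2. \tag{14}$$

Normalized eigenfunctions in the energy range satisfy $\|\nabla\psi\|\le C$. Divide each unit cube into equal subcubes, and let $e_\alpha$ be their normalized indicators. For a small enough fixed subcube size, Poincaré's inequality gives $\sum_\alpha|\langle e_\alpha,\psi\rangle|^2\ge1/2$. Thus

$$n(I)\le2\sum_\alpha\langle e_\alpha,P^\Lambda_Ie_\alpha\rangle .$$

Each $e_\alpha$ equals $\phi_j^{1/2}f$ with $\|f\|\le C$, where $j$ labels its unit cube. Equation (14) gives the first bound in Eq. (13). Since $\sup_{v_j}n(I)$ does not depend on $v_j$, it also gives

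$$\mathbb E_q\,n(I)^2\le C|I|\sum_j\mathbb E_q\sup_{v_j}n(I). \tag{15}$$

Let $I'$ be the concentric interval of triple length. Choose a smooth $g$ with $1_I\le g\le1_{I'}$ and $|g'|\le2/|I|$. From $\partial_{v_j}\operatorname{Tr}g(H_\Lambda)=\operatorname{Tr}\phi_jg'(H_\Lambda)$ we get

$$\sup_{v_j}n(I)\le n(I')+\frac2{|I|}\int_{\operatorname{supp}q}\operatorname{Tr}(\phi_jP^\Lambda_{I'})\,dv_j .$$

Because $q$ is bounded below, the expectation of the integral is at most $C\,\mathbb E_q\operatorname{Tr}\phi_jP^\Lambda_{I'}$. Using $\sum_j\phi_j=1$, the sum in Eq. (15) is at most $C(L^d+|I|^{-1})\,\mathbb E_q\,n(I')$. The first bound in Eq. (13) now gives the second.

## Appendix B: Reduction to a finite box

We prove Eq. (9) for a box of side $L$, using the contour method of Ref. [18]. Stronger estimates for constant mass and periodic background appear in Ref. [12].

Write $G$ and $G_\Lambda$ for the resolvents of $H$ and $H_\Lambda$. By (L) and Fatou's lemma, a fixed energy in $\mathcal I$ is almost surely not an eigenvalue. The projections on $I$ are then integrals of the resolvents over a rectangle through the endpoints of $I$, with horizontal sides at $\operatorname{Im}z=\pm1$. Since $\|G\|\le|\operatorname{Im}z|^{-1}$, bound (L) gives

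$$\mathbb E\|\chi_yG\chi_x\|\le C|\operatorname{Im}z|^{s-1}e^{-|x-y|/\xi},$$

and likewise for $G_\Lambda$. The right side is integrable along the contour.

Suppose next that $x,y\in\Lambda$ are both at distance at least $L/16$ from $\partial\Lambda$. Let $\theta$ be a smooth cutoff supported in $\Lambda$ and equal to one except within distance one of the boundary. Then

$$\chi_y(G_\Lambda-G)\chi_x=\chi_yG\,[H,\theta]\,G_\Lambda\chi_x .$$

By Caccioppoli's inequality, its norm is at most $C\sum\|\chi_yG\chi_i\|\,\|\chi_{i'}G_\Lambda\chi_x\|$, summed over sites near the boundary with $|i-i'|\le1$. By Cauchy–Schwarz and (L), its moment of order $s/2$ is at most $Ce^{-cL}$. Its first moment is therefore at most $C|\operatorname{Im}z|^{s/2-1}e^{-cL}$, which is again integrable.

The Gaussian heat-kernel bound [19] gives $\|P_I\chi_x\|_2+\|P_I^\Lambda\chi_x\|_2\le C$. The localized projections thus have bounded trace norms. Using $\|A\|_2^2\le\|A\|\,\|A\|_1$, we obtain for $x\in\Lambda$ with $\operatorname{dist}(x,\partial\Lambda)\ge L/8$ and all $y$,

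$$\mathbb E\|\chi_yP_I\chi_x\|_2^2\le Ce^{-c|x-y|},\qquad \mathbb E\|\chi_y(P_I-P_I^\Lambda)\chi_x\|_2^2\le Ce^{-c(L+|x-y|)}. \tag{16}$$

When $|x-y|\ge L/16$, the second bound follows by treating the two projections separately.

As $I$ and $J$ are disjoint, we may replace $X$ by $X-x_1$ in Eq. (9). Put $A=(X-x_1)P_I\chi_x$ and define $A^\Lambda$ similarly. Stationarity gives $\Psi(I\times J)=\mathbb E\|P_JA\|_2^2$. We have

$$P_JA-P_J^\Lambda A^\Lambda=P_J^\Lambda(A-A^\Lambda)+(P_J-P_J^\Lambda)A .$$

By Eq. (16), the first term has mean squared Hilbert–Schmidt norm at most $Ce^{-cL}$. In the second term, split $A=\chi A+(1-\chi)A$ with $\chi=\sum_{|y-x|\le L/8}\chi_y$. We have $\|\chi A\|\le L$, and Eq. (16) gives

$$\mathbb E\|(P_J-P_J^\Lambda)\chi\|_2^2+\mathbb E\|(1-\chi)A\|_2^2\le Ce^{-cL}.$$

This proves Eq. (9).

## Appendix C: Bounding the transition amplitude from below

We construct $\tau$ and prove Lemma 2. For sufficiently negative $z$, the whole medium is a barrier and tunneling paths add without cancellation. Subharmonicity carries the resulting lower bound to most real $z$. This use of subharmonicity goes back to Herman [20]. Fefferman, Shapiro and Weinstein [21] used a related continuation to bound tunneling in magnetic double wells.

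We use standard facts for elliptic operators with bounded coefficients [22]: Harnack's and Caccioppoli's inequalities, and the positivity of the Green function of a strictly positive operator. We also use its Combes–Thomas exponential decay [23]. All constants are uniform over configurations in $\mathcal A_y$.

Put $z_0=-\bar v-2$. Since $H_0\ge0$, we have $\operatorname{Re}\mathcal L(z)\ge\delta$ for $|z-z_0|\le1$, so $\|G(z)\|\le1/\delta$ on this disk. Suppose $\mathcal L(z)\psi=0$ with $z$ nonreal. Taking imaginary parts gives $w\psi=0$, hence $\mathcal L(z_0)\psi=0$ and $\psi=0$. Thus $G$ is meromorphic with only real poles, and $\operatorname{Im}G\ge0$ in the upper half-plane.

*One well.* For $i=0,y$, let $h_i$ be the Dirichlet restriction of $\mathcal L(z)$ to $\{|r-i|<R/2\}$. There $w=0$, so $h_i$ is independent of $z$ and $h_i\ge\delta$. Consider the Birman–Schwinger operator

$$K_i=W_i^{1/2}h_i^{-1}W_i^{1/2}\quad\text{on }L^2(\Omega_i).$$

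Let $\kappa_i$ be its largest eigenvalue and $f_i>0$ the normalized eigenfunction. Testing with the ground state that makes $i$ favorable gives

$$\delta\le1/\kappa_i\le(E_*-4\delta)+(b+\delta-E_*)=b-3\delta .$$

The function $f_i/W_i^{1/2}$ extends to a positive solution of $(h_i-W_i/\kappa_i)\psi=0$. Harnack's inequality gives $cW_i^{1/2}\le f_i\le CW_i^{1/2}$. Also, the kernel of $h_i^{-1}$ is at least $c$ on $\Omega_i\times\Omega_i$.

For a fixed small $\gamma>0$, the operator $K_i-\gamma|f_i\rangle\langle f_i|$ therefore has a nonnegative kernel and the positive eigenfunction $f_i$. By Schur's test, its norm is $\kappa_i-\gamma$. Hence $K_i\le\kappa_i-\gamma$ on $f_i^\perp$.

*Two wells.* Let $\mathcal W$ map $L^2(\Omega_0)\oplus L^2(\Omega_y)$ to $L^2(\Lambda)$ by multiplication with $W_0^{1/2}$ and $W_y^{1/2}$. Put $K(z)=\mathcal W^*G(z)\mathcal W$.

Choose smooth cutoffs $\theta_i$ equal to one for $|r-i|\le R/4$ and to zero for $|r-i|\ge R/3$. On the summand $i$, define

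$$\Theta=\theta_ih_i^{-1}W_i^{1/2},\qquad B=[H_0,\theta_i]\,h_i^{-1}W_i^{1/2}.$$

The kernel of $h_i^{-1}$ between $\Omega_i$ and a unit neighborhood of $\operatorname{supp}\nabla\theta_i$ is at most $Ce^{-cR}$. Caccioppoli's inequality then gives $\|B\|_2\le Ce^{-cR}$. Also $\|\Theta\|\le1/\delta$.

From $\mathcal L\Theta=\mathcal W+B$ we get $G\mathcal W=\Theta-GB$. Using this identity on both sides of $G$ gives

$$K(z)=K_0\oplus K_y+\mathcal R(z),\qquad \mathcal R=-\Theta^*B+\Gamma,\qquad \Gamma(z)=B^*G(z)B .$$

Fix a sufficiently small $\varepsilon>0$, independent of $R$. Let $\mathcal D$ be the set of $z$ that are not poles of $G$ and satisfy $\|\Gamma(z)\|<\varepsilon$. For large $R$, the set $\mathcal D$ contains the disk $|z-z_0|\le1$, and $\|\mathcal R\|\le2\varepsilon$ on $\mathcal D$.

*The amplitude.* Put $T=\alpha-K(z)$ with $\alpha=\operatorname{diag}(\alpha_0,\alpha_y)$ and $|\alpha_i-\kappa_i|\le\gamma/2$. Let $\Pi$ project onto the span of $f_0,f_y$, and put $\Pi'=1-\Pi$. On the range of $\Pi'$, we have $\|(\Pi'T\Pi')^{-1}\|\le4/\gamma$. The Schur complement of $T$ is the $2\times2$ matrix

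$$F=\operatorname{diag}(\alpha_i-\kappa_i)-\Pi\mathcal R\Pi-\Pi\mathcal R\Pi'(\Pi'T\Pi')^{-1}\Pi'\mathcal R\Pi . \tag{17}$$

Its last term has norm $O(\varepsilon^2)$ and Lipschitz constant $O(\varepsilon^2)$ in $\alpha$. By the contraction principle, the resonance conditions $F_{00}=F_{yy}=0$ have a unique solution $\alpha(z)$. It is analytic on $\mathcal D$, real for real $z$, and satisfies $|\alpha_i-\kappa_i|\le3\varepsilon$. We define

$$\tau(z)=F_{0y}(\alpha(z),z).$$

Then $|\tau|\le3\varepsilon<1$ and $\tau(\bar z)=\overline{\tau(z)}$.

The off-diagonal blocks of $\mathcal R$ are $K_{0y}$ and its transpose. Without them, the last term of Eq. (17) would be diagonal. That term has Lipschitz constant $O(\varepsilon)$ in $\mathcal R$, so

$$|\tau+\langle f_0,K_{0y}f_y\rangle|\le C\varepsilon\|K_{0y}\|. \tag{18}$$

At $z_0$, the kernel of $G$ is positive. By Harnack's inequality, it is comparable to $G(0,y)$ on $\Omega_0\times\Omega_y$. Thus $\|K_{0y}\|\le CG(0,y)$ and $\langle f_0,K_{0y}f_y\rangle\ge cG(0,y)$. A chain of $O(L)$ Harnack inequalities gives $G(0,y)\ge e^{-CL}$. For small $\varepsilon$, Eq. (18) yields

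$$|\tau(z_0)|\ge e^{-CL}.$$

*Continuation.* The function $\ln|\tau|$ is subharmonic and negative. Its mean-value inequality on $|z-z_0|=1$, together with conjugation symmetry, provides a point $z_1$ on this circle with $\operatorname{Im}z_1\ge1/2$ and $\ln|\tau(z_1)|\ge-CL$.

To handle the points outside $\mathcal D$, define in the upper half-plane

$$\mathcal H(z)=\ln\big|\det\big(1-\mathrm i\,\Gamma(z)/\varepsilon\big)\big| .$$

The operator $\Gamma$ is trace class and $\operatorname{Im}\Gamma\ge0$. Therefore

$$e^{2\mathcal H}=\det\big(1+2\operatorname{Im}\Gamma/\varepsilon+\Gamma^*\Gamma/\varepsilon^2\big)\ge1+\|\Gamma\|^2/\varepsilon^2 .$$

So $\mathcal H$ is harmonic and nonnegative, and $\mathcal H\ge\frac12\ln2>\frac14$ outside $\mathcal D$. Moreover, $\mathcal H(z_1)\le\|B\|_2^2/(\delta\varepsilon)\le Ce^{-cR}$. Set

$$\Phi=\max\Big\{0,\;1-4\mathcal H+\frac{\ln|\tau|}{ML}\Big\}\ \text{ on }\mathcal D,\qquad\Phi=0\ \text{ elsewhere}.$$

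This function is subharmonic on $\mathcal D$ and vanishes on $\{\mathcal H>1/4\}$. These two open sets cover the upper half-plane, so $\Phi$ is subharmonic there. It satisfies $0\le\Phi\le1$ and

$$\Phi(z_1)\ge1-Ce^{-cR}-C/M .$$

Away from the discrete set of poles, $\Phi$ extends continuously to the real axis. It vanishes at every such point that is not transparent. By the Poisson inequality, the nontransparent points have harmonic measure at most $Ce^{-cR}+C/M$ as seen from $z_1$. The Poisson kernel is bounded below on $[-\delta,\delta]$, and $M=e^R$. This proves Lemma 2.

## Appendix D: Evaluating the dipole of a resonant pair

We prove Lemma 3. Take $\alpha=\alpha(z)$ and $\lambda=\alpha^{-1}$. For small $\varepsilon$, both depths lie in $[\delta/2,\,b-5\delta/2]$. The operator (10) is then $\hat{\mathcal L}=\mathcal L-\mathcal W\lambda\mathcal W^*$. Define

$$\varphi_i=f_i+(\Pi'T\Pi')^{-1}\Pi'\mathcal Rf_i,\qquad \psi_i=G\mathcal W\varphi_i .$$

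By construction, $T\varphi_0=\tau f_y$ and $T\varphi_y=\tau f_0$. We also have $\hat{\mathcal L}\psi_i=\mathcal W\lambda T\varphi_i$ and $\mathcal W^*\psi_i=(\alpha-T)\varphi_i$. These identities give

$$\|\hat{\mathcal L}\psi_i\|\le C|\tau|,\qquad\langle\psi_0,\hat{\mathcal L}\psi_y\rangle=\tau,\qquad|\langle\psi_i,\hat{\mathcal L}\psi_i\rangle|\le C\tau^2 . \tag{19}$$

They also give $\langle f_i,\mathcal W^*\psi_i\rangle=\alpha_i$, so $\|1_{\Omega_i}\psi_i\|\ge c$.

By Eq. (11), $\|K_{0y}\|\lesssim e^{-c_1|y|}$. Equation (18) gives the same bound for $|\tau|$. The component of $\varphi_i$ in the other well vanishes when the off-diagonal blocks of $\mathcal R$ are removed, so its norm is at most $C\|K_{0y}\|$. Using Eq. (11) again,

$$\|e^{c_1|r-i|}\psi_i\|\lesssim1. \tag{20}$$

In particular, $\langle\psi_0,\psi_y\rangle$ is exponentially small in $L$. Put $t=|\tau|/(\|\psi_0\|\,\|\psi_y\|)$. Transparency and the bounds just obtained place $t$ in the stated range.

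Next, $\hat{\mathcal L}$ has at most two eigenvalues in $[-\Delta,\Delta]$, where $\Delta=L^{-2d-3}$. Otherwise, there would be a unit vector $\psi$ with $\|\hat{\mathcal L}\psi\|\le\Delta$ such that $\zeta=\lambda\mathcal W^*\psi$ satisfies $\Pi\zeta=0$. We have

$$\psi=G(\mathcal W\zeta+\hat{\mathcal L}\psi),\qquad T\zeta=\mathcal W^*G\hat{\mathcal L}\psi .$$

The second identity and the bound on $(\Pi'T\Pi')^{-1}$ give $\|\zeta\|\le C\|G\|\Delta$. The first then gives $1\le CL^{2d+2}\Delta=C/L$, a contradiction.

Let $P$ be the spectral projection of $\hat{\mathcal L}$ on $[-\Delta,\Delta]$. Equation (19) gives $\|(1-P)\psi_i\|\le C|\tau|/\Delta$, which is exponentially small. Thus $P$ has rank two. Replacing $\psi_i$ by $P\psi_i$ changes the matrix elements in Eq. (19) by at most $C\tau^2/\Delta=t\,o(1)$.

Write $\hat\psi_i=\psi_i/\|\psi_i\|$. In an orthonormal basis of the range of $P$ that lies within $o(1)$ of $(\hat\psi_0,\hat\psi_y)$, the operator $\hat{\mathcal L}$ is

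$$t\left[\operatorname{sgn}\tau\begin{pmatrix}0&1\\1&0\end{pmatrix}+o(1)\right].$$

Its eigenvalues are $\pm t(1+o(1))$. Its eigenvectors are $(\hat\psi_0\pm\operatorname{sgn}\tau\,\hat\psi_y)/\sqrt2+o(1)$.

Now change each depth by at most $\beta t$, with $\beta$ small. This is a perturbation of norm at most $\beta t$. The two eigenvalues are separated from each other and from the rest of the spectrum by at least $t$. They therefore move by at most $\beta t$, and their eigenvectors move by $O(\beta)$. Since $\|X\|\le L_1$ on $\Lambda$, Eq. (20) gives

$$|\langle\psi_+,X\psi_-\rangle|\ge\tfrac12|y_1|-e^{CR^d}-CL_1\big(\beta+o(1)\big).$$

Recall that $|y_1|\ge c_0L$, $L_1\lesssim L$ and $\|1_{\Omega_i}\hat\psi_i\|\gtrsim1$. Choosing $\beta=e^{-CR^d}$ with a large enough constant gives both bounds in Eq. (12). The admissible depths fill a square of area $4\beta^2t^2\gtrsim t^2$. This proves Lemma 3.
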